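\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cou}{\mathcal C}
\newcommand{\dis}{\mathcal D}
\newcommand{\hb}{\mathsf h}
\newcommand{\cb}{\mathsf c}
\newcommand{\HO}{\mathsf H}
\newcommand{\CO}{\mathsf C}
\newcommand{\FO}{\mathsf F}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Inventory accumulation across the phase transition}
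\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Sheffield's two-product inventory model, a fraction $p$ of the customers take the freshest item regardless of type. The discrepancy between the two inventories is known to scale to Brownian motion when $p\le 1/2$. We show that when $p>1/2$ it has order $n^{1/4}$ after $n$ steps and scales to the head of a Brownian snake, with a diffusion constant given by an explicit infinite product. At $p=1/2$ we show that its variance is asymptotic to $4\pi^2n/\log^2n$, as conjectured by Da Silva, Hu, Powell and Wong.

We then let $p$ depend on $n$ in an arbitrary way and find all possible scaling limits. Brownian motion gives way to the snake when $n$ is of order $\exp(\pi^2/\sqrt{2p-1})$, and on that scale there is a third limit, whose law we determine. The results apply to the trees that encode infinite critical Fortuin--Kasteleyn planar maps, for all values of $q$.
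\end{abstract}

\section{Introduction}

Picture a restaurant that keeps hamburgers and cheeseburgers in a single stack. New burgers go on top. Some customers ask for the highest burger of a given type, and the others, a fraction $p$ of the total, take whatever is on top. Sheffield \cite{She} introduced this model to encode critical Fortuin--Kasteleyn (FK) planar maps. He proved that the net change $\cou_n$ in the number of burgers and the net change $\dis_n$ in the excess of hamburgers over cheeseburgers, both divided by $\sqrt n$, scale to independent Brownian motions with variances $1$ and $\max\{1-2p,0\}$.

For $p\ge1/2$ this says that $\dis_n=o(\sqrt n)$, and one would like to know what $\dis$ looks like on its own scale. Da Silva, Hu, Powell and Wong \cite{DHPW} answered the question at $p=1/2$: the scale is $2\pi\sqrt n/\log n$ and the limit is again Brownian. They also showed that the limit points of $n^{-1}\log^2n\,\Var[\dis_n]$ lie in $[4\pi^2,8\pi^2]$, and conjectured that the limit is $4\pi^2$. For $p>1/2$ the corresponding maps are known to scale to continuum random trees \cite{Feng,OA1}. As far as we know, however, the order of $\dis_n$ has been found only at $p=1$, where $\dis$ is a discrete snake by construction and has order $n^{1/4}$ \cite[Section 2.3]{She}.

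Section \ref{s.setup} states a theorem that covers every $p\in[0,1]$, and indeed every sequence $p=p_n$. For each $p>1/2$ there is an explicit length $T$ such that $\dis$ resembles a Brownian motion over times much shorter than $T^2$ and a Brownian snake over times much longer than $T^2$. As $p\downarrow1/2$, the behavior over times of order $T^2$ has a limit of its own. The theorems of \cite{She} and \cite{DHPW} are the cases in which $p\le1/2$ is fixed. Our proof does not use them.

Section \ref{s.proofs} contains the proofs. They begin with the reduced walks of Berestycki, Laslier and Ray \cite{BLR}. One application of the optional stopping theorem shows that a Laplace transform attached to these walks maps a half-plane conformally onto the inside of a conic. The conic is a hyperbola for $p<1/2$, a parabola for $p=1/2$ and an ellipse for $p>1/2$. Section \ref{s.maps} restates the results for planar maps, and an appendix lists what remains open.

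We remark that the exact solvability used here has a history. For $p\le1/2$ our Laplace transform is another form of the $O(n)$ partition function computed in \cite{DHPW} and by Berestycki and Da Silva \cite{BD}, using the resolvent equation of \cite{BBG}. Quadratic relations like \eqref{e.quad} below, and their solution by theta functions, appear in the work of Eynard and Kristjansen on the $O(n)$ matrix model, including the range $n>2$ \cite{EK1,EK2}. Our way of deriving the relation is a version of the kernel method for walks in a quadrant \cite{FIM}.

\section{Discrepancy fluctuations: setup and theorem statement}\label{s.setup}

\subsection{Words, stacks and walks}

We write $\hb,\cb$ for the two kinds of burger, $\HO,\CO$ for the corresponding orders, and $\FO$ for a flexible order. Let $X(n)$, $n\in\Z$, be i.i.d.\ letters equal to $\hb,\cb,\HO,\CO,\FO$ with probabilities $\frac14,\frac14,\frac{1-p}4,\frac{1-p}4,\frac p2$. Reading from left to right, each order is {\bf matched} to the most recent unconsumed burger that it can accept. The {\bf reduced form} of a finite word lists the orders that find no match within the word, followed by the burgers that find none. In the bi-infinite word every letter a.s.\ has a match \cite[Proposition 2.2]{She}. The burgers that have been produced but not consumed by time $n$ form the {\bf stack} at time $n$, with the newest on top.

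The {\bf count} $\cou_n$ increases by one at each burger and decreases by one at each order. The {\bf discrepancy} $\dis_n$ increases by one when a hamburger is produced or a cheeseburger is consumed, and decreases by one otherwise. We set $\cou_0=\dis_0=0$ and interpolate linearly. Both processes have stationary increments, and exchanging the two types replaces $\dis$ by $-\dis$.

\subsection{Three scaling limits: main theorem}

Throughout the paper $\eps=2p-1$. For $p>1/2$ define $\beta\in(0,\infty]$ by $\tanh\beta=\sqrt\eps$, and set
\begin{equation}\label{e.T}
T=\frac1\eps\prod_{j=1}^\infty\coth^4(j\beta),\qquad \sigma^2=2\eps^2T-1 .
\end{equation}
Thus $T=\sigma=1$ at $p=1$, and we will see that $T\sim(2\pi)^{-2}e^{\pi^2/(2\sqrt\eps)}$ as $p\downarrow1/2$. For $p\le1/2$ set $T=\infty$.

Let $B$ and $B'$ be independent standard two-sided Brownian motions. The {\bf head of the Brownian snake} driven by $B$ (see \cite{LG}) is the continuous process $Z$ with $Z_0=0$ which, given $B$, is centered Gaussian with
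$$\E[(Z_t-Z_s)^2\mid B]=B_s+B_t-2\min_{[s,t]}B .$$

\begin{theorem}\label{t.main}
Let $n\to\infty$, and let $p\in[0,1]$ depend on $n$ in any way. The following limits hold in law, for uniform convergence on compact sets of $t\in\R$, together with all moments at fixed $t$.
\begin{enumerate}
\item If $n/T^2\to0$, then
$$\Bigl(\frac{\cou_{nt}}{\sqrt n},\frac{\dis_{nt}}{\sqrt{v_n}}\Bigr)\to(B_t,B'_t),\qquad v_n=n\,\eps\cot^2\Bigl(\frac{\sqrt\eps\,\log n}{2\pi}\Bigr).$$
Here $v_n$ means $4\pi^2n/\log^2n$ if $\eps=0$, and $n|\eps|\coth^2\bigl(\sqrt{|\eps|}\log n/(2\pi)\bigr)$ if $\eps<0$.
\item If $n/T^2\to\infty$, then
$$\Bigl(\frac{\cou_{nt}}{\sqrt n},\frac{\dis_{nt}}{\sigma n^{1/4}}\Bigr)\to(B_t,Z_t).$$
\item If $n/T^2\to c\in(0,\infty)$, which forces $p\downarrow1/2$, then
$$\Bigl(\frac{\cou_{T^2t}}{T},\frac{\dis_{T^2t}}{\eps T}\Bigr)\to(B_t,Z^*_t),$$
where $(B,Z^*)$ is a continuous process whose law does not depend on the sequence. This law is given by \eqref{e.Phi} and \eqref{e.law} below.
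\end{enumerate}
\end{theorem}

Every sequence has a subsequence of one of these three kinds. For fixed $p$ the theorem reads as follows.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|}
\hline
$p<1/2$ & $\Var[\dis_n]\sim(1-2p)n$ & Brownian motion\\ \hline
$p=1/2$ & $\Var[\dis_n]\sim4\pi^2n/\log^2n$ & Brownian motion\\ \hline
$p>1/2$ & $\Var[\dis_n]\sim\sigma^2\sqrt{8n/\pi}$ & Brownian snake\\ \hline
\end{tabular}
\end{center}

One expression gives the order of the variance in all cases. Let
$$\Omega=\{\zeta\in\mathbb C:\re\zeta>0,\ (\im\zeta)^2<\re\zeta-\eps(\re\zeta)^2\}.$$
Let $m$ be the conformal map from $\{\re\lambda>0\}$ onto $\Omega$ such that $\lambda m(\lambda)\to1$ at infinity and such that $m(0)=1/\eps$ if $\eps>0$, and $m(0)=\infty$ otherwise. For real $n\ge1$ put
\begin{equation}\label{e.V}
\mu(n)=1/m(n^{-1/2}),\qquad \alpha(n)=\mu(n)-\eps,\qquad V(n)=n\alpha(n).
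\end{equation}

\begin{theorem}\label{t.var}
There is an absolute constant $C$ such that $C^{-1}V(n)\le\Var[\dis_n]\le CV(n)$ for all $p\in[0,1]$ and all integers $n\ge1$.
\end{theorem}

\section{Discrepancy fluctuations: constructions and proofs}\label{s.proofs}

Sections \ref{ss.walks}--\ref{ss.scales} solve for the law of the stack at a fixed time. Sections \ref{ss.variance}--\ref{ss.tight} establish moment bounds and tightness. The remaining sections identify the three limits.

Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ never depend on $p$ or $n$. They may depend on the order of a moment or on fixed arguments of a transform. We will often use {\bf Rosenthal's inequality}: for $r\ge2$ and i.i.d.\ centered $\xi_i$,
$$\Bigl\|\max_{j\le k}|\xi_1+\dots+\xi_j|\Bigr\|_r\le C_r\bigl(k^{1/2}\|\xi_1\|_2+k^{1/r}\|\xi_1\|_r\bigr).$$
Its limiting form applies to compensated compound Poisson processes.

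\subsection{Two independent walks}\label{ss.walks}

As in \cite[Section 3.1]{She}, let $J$ be the least $j$ such that the reduced form of $X(-j)\cdots X(-1)$ contains a burger. That reduced form consists of one burger and some number $K\ge0$ of orders for the opposite type. Let $S_j$ be the count of $X(-j)\cdots X(-1)$. This is a simple random walk with $S_j\le0$ for $j<J$ and $S_J=1-K$. So $J<\infty$ a.s., and optional stopping gives
\begin{equation}\label{e.ost}
\E[K;J\le n]+\E[1-S_n;J>n]=1 .
\end{equation}
In particular $\E K\le1$.

Following \cite{BLR}, read $X(0),X(-1),\ldots$ and cut this sequence into i.i.d.\ {\bf steps}. A step is either a single letter other than $\FO$, or the whole word from an $\FO$ back to its match. In the second case the step has $J+1$ letters and reduces to $\HO^K$ or $\CO^K$, in law, according as the match is $\cb$ or $\hb$. Let the steps arrive at the times of a Poisson process of rate $4$. Let $h_s$ be the number of $\HO$'s minus the number of $\hb$'s in the reduced forms of the steps that arrive by time $s$, and define $c_s$ likewise. We assign an $\FO$-step to $h$ if its match is $\cb$, and to $c$ otherwise. After each step is replaced by its reduced form, the two types no longer interact. This has three consequences.
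\begin{enumerate}
\item The processes $h$ and $c$ are i.i.d. Each jumps by $-1$ at rate $1$, by $+1$ at rate $1-p$, and by a copy of $K$ at rate $p$. The drift is $-p(1-\E K)\le0$.
\item Read from the top, the stack at time $0$ has a hamburger for each new minimum of $h$ and a cheeseburger for each new minimum of $c$, in the order in which these occur.
\item When one of the walks first hits $-1$, the number of letters read and the position of the other walk have the joint law of $(J,K)$.
\end{enumerate}

Let $\tau<\infty$ be the hitting time of $-1$ by $h$, and let $L$ be the number of letters in the steps assigned to $h$ up to that time. For $0<t\le1$, $0<|x|\le1$ and $\re\lambda\ge0$, set
\begin{gather*}
G_t(x)=\E[t^Jx^K],\qquad u_t(\lambda)=\E[t^Le^{-\lambda\tau}],\\
\psi_t(x)=t/x+(1-p)tx+ptG_t(x)-2 .
\end{gather*}
We omit the subscript when $t=1$. Since $h$ moves down only by unit jumps, conditioning on its first jump shows that $u_t(\lambda)\ne0$ and
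\begin{equation}\label{e.inverse}
\psi_t(u_t(\lambda))=\lambda .
\end{equation}

\begin{lemma}\label{l.quad}
For real $\xi$, the number $x=u_t(i\xi)$ satisfies
\begin{equation}\label{e.quad}
(t^{-1}-\re x)^2+\eps(\im x)^2+t^{-1}\xi\im x=t^{-2}-1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e.inverse} we have $\psi_t(x)=i\xi$ and $\psi_t(\bar x)=-i\xi$. These sum to zero, so $x^{h_s}\bar x^{c_s}$, multiplied by $t$ to the number of letters read, is a martingale. It is bounded until one of the walks hits $-1$. Optional stopping and the third observation above give $2=G_t(\bar x)/x+G_t(x)/\bar x$, that is,
$$2|x|^2=2\re\bigl(xG_t(x)\bigr).$$
Substituting $ptxG_t(x)=(2+i\xi)x-t-(1-p)tx^2$ yields
$$t\bigl((\re x)^2+\eps(\im x)^2+1\bigr)=2\re x-\xi\im x,$$
which is \eqref{e.quad}.
\end{proof}

\subsection{A conformal map onto a conic}\label{ss.conic}

\begin{proposition}\label{p.conic}
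For every $p$ and every $\lambda$ with $\re\lambda>0$,
$$\frac{1-u(\lambda)}\lambda=\int_0^\infty e^{-\lambda s}\,\P(\tau>s)\,ds=m(\lambda).$$
Moreover $p(1-\E K)=\max\{\eps,0\}$.
\end{proposition}

The last statement recovers the value of $\chi=1+\E K$ found in \cite[Lemma 3.1]{She}.

\begin{proof}
During this proof let $m$ denote $(1-u(\lambda))/\lambda$. Clearly $\lambda m(\lambda)\to1$ at infinity. With $y=1-u(\lambda)$, equation \eqref{e.inverse} becomes
\begin{equation}\label{e.oneoverm}
\frac1{m(\lambda)}=\frac y{1-y}+p-p\,\E\Bigl[\frac{1-(1-y)^K}y\Bigr].
\end{equation}
The quotient inside the expectation has modulus at most $K$, so the right side tends to $p(1-\E K)$ as $\lambda\to0$. Hence $m$ is a continuous map from the closed half-plane, including $\infty$, to the Riemann sphere.

Substituting $x=1-i\xi m(i\xi)$ into \eqref{e.quad} with $t=1$ gives
$$(\im m)^2=\re m-\eps(\re m)^2$$
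on the imaginary axis minus the origin. Since $m(\infty)=0$, continuity shows that the whole boundary is mapped into $\partial\Omega$. The value $m(0)\in(0,\infty]$ must then be $1/\eps$ if $\eps>0$ and $\infty$ otherwise. This gives the formula for $\E K$.

Next, $\im m(\lambda)<0$ whenever $\im\lambda>0$. In the open half-plane this is because $e^{-s\re\lambda}\P(\tau>s)$ is strictly decreasing. On the axis it is because $\im m(i\xi)=-(1-\re u(i\xi))/\xi$ and $\tau$ has a density. So the two halves of the axis are mapped into the two halves of $\partial\Omega$, and the boundary map has degree $\pm1$. Also $m>0$ on the positive reals, so $m$ omits the value $-1\notin\overline\Omega$. The argument principle applied to $1/(1+m)$ now shows that $m$ is a bijection onto $\Omega$.
\end{proof}

\begin{lemma}\label{l.explicit}
If $p>1/2$, then
\begin{equation}\label{e.dual}
m(\lambda)+m\bigl(1/(T\lambda)\bigr)=1/\eps .
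\end{equation}
For $p<1$, the map $m$ has the following parametrization by $z$ in the strip $|\im z|\le1/2$:
\begin{align*}
\eps>0:&\quad m=\frac{\sinh^2(\beta/2)+\sin^2\beta z}{\eps\cosh\beta},&&\lambda=\frac{\pi\tanh\beta}\beta\sum_{j\in\Z}\sech\pi\Bigl(z-\frac{\pi j}\beta\Bigr);\\
\eps=0:&\quad m=\tfrac14+z^2,&&\lambda=\pi\sech\pi z;\\
\eps<0:&\quad m=\frac{\sin^2(\gamma/2)+\sinh^2\gamma z}{|\eps|\cos\gamma},&&\lambda=\frac{\pi\tan\gamma}\gamma\sech\pi z,
\end{align*}
where $\gamma=\arctan\sqrt{|\eps|}$.
\end{lemma}

\begin{proof}
Suppose $\eps\le0$. The expressions for $m$ and $\lambda$ map the open strip, modulo $z\mapsto-z$, conformally onto $\Omega$ and onto the half-plane. We have $m\to\infty$ and $\lambda\to0$ at the ends of the strip, and $\lambda m\to1$ as $z\to i/2$. This proves the last two rows. If $p=1$ then $m=1/(1+\lambda)$ and \eqref{e.dual} is clear.

Now let $0<\eps<1$. The ellipse $\Omega$ is symmetric under $\zeta\mapsto1/\eps-\zeta$, which exchanges its two ends. So \eqref{e.dual} holds with {\em some} positive constant $T$. The expression for $m$ can be written as $1-2\eps m=\cos(2\beta z)/\cosh\beta$. It maps the strip onto $\overline\Omega$ and the boundary lines onto $\partial\Omega$. Thus $\lambda$ is an even, $\pi/\beta$-periodic function of $z$, real on $\R$ and imaginary on the boundary lines. By reflection it extends to a meromorphic function with $\lambda(z+i)=-\lambda(z)$. Modulo $i\Z+(\pi/\beta)\Z$ it has one simple pole, at $i/2$, where $\lambda m\to1$. By \eqref{e.dual} it has one simple zero, at $i/2+\pi/(2\beta)$, and $\lambda(\pi/(4\beta))=T^{-1/2}$.

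The series in the statement has the same periodicity, antiperiodicity, poles and residues. It therefore equals $\lambda$ by Liouville's theorem. Comparing zeros and poles instead gives
$$\lambda=T^{-1/2}\prod_{j\ge1}\frac{\cosh((2j-1)\beta)+\cos2\beta z}{\cosh((2j-1)\beta)-\cos2\beta z}.$$
(To see that the product is antiperiodic, write its $j$th factor as the product of the two numbers $\coth((j-\frac12)\beta\pm i\beta z)$.) Let $z\to i/2$. The first factor is $(1-\eps m)/(\eps m)$, and the $j$th tends to $\coth(j\beta)\coth((j-1)\beta)$ for $j\ge2$. So $\lambda m\to1$ gives $T^{1/2}=\coth\beta\prod_{j\ge1}\coth^2(j\beta)$, which is \eqref{e.T}.
\end{proof}

Evaluating the series at $z=\pi/(4\beta)$ gives $T^{-1/2}\sim2\pi e^{-\pi^2/(4\beta)}$ as $\beta\to0$. This is the asymptotic formula announced after \eqref{e.T}.

\begin{lemma}\label{l.nu}
Let $p>1/2$ and $\nu_r=2-p+p\,\E K^r$. Then $h$ has drift $-\eps$, $\nu_2=\eps\sigma^2$, and $1\le\sigma^2\asymp\eps^2T$. For integers $r\ge2$ we have $\nu_r\lesssim\eps^{r+1}T^{r-1}$.
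\end{lemma}

\begin{proof}
The drift comes from Proposition \ref{p.conic}, as does $\E\tau=1/\eps$. Steps are assigned to $h$ at rate $2$, so $u(\lambda)$ is a probability generating function evaluated at $2/(2+\lambda)$. Hence $m$ extends analytically to $|\lambda|>4$, with $|m|\le2/|\lambda|$ there. By \eqref{e.dual}, $m$ also extends to $|\lambda|<1/(4T)$, where $|m-1/\eps|\le1/2$ and $m'(0)=-T$. It follows that $\E\tau^2=2T$ and, by Cauchy's estimates, $\E\tau^r\lesssim T^{r-1}$.

The martingale $h_s+\eps s$, stopped at $\tau$, has integrable total variation and ends at $\eps\tau-1$. The $r$th absolute powers of its jumps have expected sum $\nu_r\E\tau$. Taking $r=2$ gives $\nu_2/\eps=\E(\eps\tau-1)^2=\sigma^2$. As $\nu_2\ge1$, we get $\sigma^2\ge1$ and $\eps^2T\ge1$. For general $r$, the Burkholder--Davis--Gundy and Doob inequalities give $\nu_r/\eps\lesssim\E|\eps\tau-1|^r\lesssim\eps^rT^{r-1}$.
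\end{proof}

\subsection{Some estimates on the scale $V(n)$}\label{ss.scales}

Put $y(n)=1-u(n^{-1/2})=1/(\sqrt n\,\mu(n))$. The functions $\mu$, $\alpha$ and $y$ are positive, continuous and decreasing, and $y(n)\to0$.

\begin{lemma}\label{l.scales}
\begin{enumerate}
\item[(a)] If $n\ge T^2$, then $V(n)\asymp\eps^2T\sqrt n\asymp\sigma^2\sqrt n$.
\item[(b)] If $1\le k\le n\le T^2$, then $\mu(n)^2+\log^{-4}(n+1)\lesssim\alpha(n)$ and $\alpha(k)\lesssim(n/k)^{1/4}\alpha(n)$.
\item[(c)] If $n\to\infty$ and $n/T^2\to0$, then $V(n)\sim v_n$ and $\mu(n)^2=o(\alpha(n))$. In this case $\alpha(k)\sim\alpha(n)$ whenever $y(k)\asymp V(n)^{-1/2}$.
\end{enumerate}
In particular, for all $p$ and $1\le k\le n$,
\begin{equation}\label{e.Vgrowth}
V(k)\lesssim(k/n)^{1/2}V(n).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e.dual}, $\alpha(n)=\eps\,m(\sqrt n/T)/m(n^{-1/2})$. We have $\lambda m(\lambda)\in[1/3,1]$ for $\lambda\ge1$, and $\eps m(\lambda)\in[1/2,1]$ for $\lambda\le T^{-1/2}$. This proves (a). If $\eps>0$ and $\beta>1$, then $T$ is bounded, (b) follows from (a) and monotonicity, and (c) does not arise. In the other cases let $z\ge0$ be the parameter in Lemma \ref{l.explicit} that corresponds to $\lambda=n^{-1/2}$.

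Suppose $\eps>0$ and $\beta\le1$, and put $z_*=\pi/(2\beta)$. On $[0,z_*]$ the series satisfies $\lambda(z)\asymp e^{-\pi z}$. Also $\lambda(0)\ge1$ and $\lambda(z_*)=1/(T\lambda(0))$. So for $1\le n\le T^2$ we have $z\in[0,z_*]$ and
$$2\pi z=\log n+O(1),\qquad 2\pi(z_*-z)=\log(T^2/n)+O(1).$$
Lemma \ref{l.explicit} gives $\mu(n)\asymp(1+z)^{-2}$ and
$$\alpha(n)=\eps\,\frac{\sinh^2(\beta/2)+\cos^2\beta z}{\sinh^2(\beta/2)+\sin^2\beta z}\asymp\frac{(1+z_*-z)^2}{(1+z)^2(1+z_*)^2}.$$
Thus $\sqrt{\alpha(n)}/\mu(n)\asymp1+d$, where $d=\min\{z,z_*-z\}$, and (b) follows. In the setting of (c) we have $d\to\infty$, so $\alpha(n)\sim\eps\cot^2\beta z$ and $\mu(n)^2=o(\alpha(n))$. This equivalent is unchanged if $z$ moves by $o(d)$. Since $\beta z=\sqrt\eps\log n/(2\pi)+O(\beta)$, we get $V(n)\sim v_n$. Moreover $n'=nd^4$ satisfies
\begin{equation}\label{e.nprime}
\alpha(n')\sim\alpha(n),\qquad y(n')=o(V(n)^{-1/2}).
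\end{equation}
Since $V(n)^{-1/2}=o(y(n))$, the last claim in (c) follows by monotonicity.

Suppose $\eps\le0$. Again $2\pi z=\log n+O(1)$. Now $\mu(n)\lesssim(1+z)^{-2}$ and $\alpha(n)\asymp|\eps|+(1+z)^{-2}$, which gives (b) and $\mu^2=o(\alpha)$. As $z\to\infty$ we have $\alpha(n)\sim|\eps|\coth^2\gamma z\sim v_n/n$, where the middle term means $z^{-2}$ if $\eps=0$. To obtain \eqref{e.nprime} we may pass to a subsequence. If $\gamma z$ is bounded, take $n'=nz^4$. If $\gamma z\to\infty$, then $\alpha(n')\ge|\eps|\sim\alpha(n)$ for all $n'$, so any large enough $n'$ works.
\end{proof}

\subsection{Unmatched flexible orders and a variance bound}\label{ss.variance}

For a finite word $w$, let $N(w)$ be the number of $\FO$'s with no match in $w$. Let $\dis'(w)$ be the discrepancy of $w$ when these letters are counted as zero. We write $N_n$ and $\dis'_n$ when $w=X(1)\cdots X(n)$. Then $|\dis_n-\dis'_n|\le N_n$, and the advantage of $\dis'$ is that it is independent over disjoint intervals. The next proof adapts the covariance calculation of \cite[Section 3.1]{She}, which becomes exact for $\dis'$.

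\begin{lemma}\label{l.second}
Fix $r\ge1$. For all $n$ we have $\|\dis'_n\|_2+\|N_n\|_r\lesssim\sqrt n$. For $n\le T^2$ we have $\|\dis'_n\|_2+\|N_n\|_r\lesssim\sqrt{V(n)}$. If $n\to\infty$ and $n/T^2\to0$, then $\E N_n=o(\sqrt{V(n)})$.
\end{lemma}

\begin{proof}
Take $y=y(n)$ in \eqref{e.oneoverm} and use $(1-(1-y)^K)/y\le\min\{K,1/y\}$. This gives
\begin{equation}\label{e.trunc}
p\bigl(1-\E[K;J\le n]\bigr)\le\mu(n)\bigl(1+\sqrt n\,\P(J>n)\bigr)\lesssim\mu(n).
\end{equation}
The last step holds because $J>n$ forces $S_1,\ldots,S_n\le0$. A simple random walk started at $-a\le0$ stays nonpositive for $n$ steps with probability $O((1+a)/\sqrt n)$. Hence \eqref{e.ost} and \eqref{e.trunc} give $p\,\P(J>2n)\lesssim\mu(n)/\sqrt n$. Since $\sqrt n\,\mu(n)$ is increasing and at least $1$, we conclude that
\begin{equation}\label{e.Jtail}
p\,\P(J>n)\lesssim\mu(n)/\sqrt n\le\mu(n)^2 .
\end{equation}

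Now add one letter to a word of length $n$. It can be correlated with $\dis'_n$ only if it is an $\FO$ with a match in the word. In that case the preceding $J$ letters contribute $\pm(K+1)$ and the $\FO$ contributes $\mp1$, with a sign that is uniform and independent of the earlier letters. Therefore
\begin{align*}
\E[(\dis'_{n+1})^2]-\E[(\dis'_n)^2]&=1-\tfrac p2\P(J>n)-p\,\E[K+1;J\le n]\\
&=-\eps+p\bigl(1-\E[K;J\le n]\bigr)+\tfrac p2\P(J>n).
\end{align*}
The first line is at most $1$. The second is at most $\alpha(n)+O(\mu(n)^2)$, by \eqref{e.trunc} and \eqref{e.Jtail}. Summing and using Lemma \ref{l.scales}(b) proves the bounds on $\dis'_n$.

Next, $\E N_n=\frac p2\sum_{k<n}\P(J>k)\lesssim1+\sum_{1\le k<n}\mu(k)/\sqrt k$. This is always $O(\sqrt n)$, and it is $O(\sqrt{V(n)})$ for $n\le T^2$ by Lemma \ref{l.scales}(b). In the last case of the lemma, the terms with $k\le\delta n$ contribute $O(\delta^{3/8}\sqrt{V(n)})$. The others contribute $O(\sqrt{n/\delta}\,\mu(n))=o(\sqrt{V(n)})$. Let $\delta\to0$.

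Finally, no burgers remain just after an unmatched $\FO$, so the unmatched $\FO$'s form a renewal process. Hence $\P(N_n\ge j+k)\le\P(N_n\ge j)\P(N_n\ge k)$, and $\|N_n\|_r\lesssim1+\E N_n$.
\end{proof}

Because $\P(J>k)$ is decreasing, the formula for $\E N_n$ also shows that, for fixed $\kappa\ge0$,
\begin{equation}\label{e.killing}
p\,\E\bigl[1-e^{-\kappa^2(J+1)/(2n)}\bigr]\lesssim(1+\E N_n)/n .
\end{equation}

We will need the following transform. In the sum $\sum_nt^n\E[e^{i\theta\cou_n+i\omega\dis'_n}]$, with $0<t<1$, condition on the last letter. First count it as unmatched if it is an $\FO$. Then correct for the case that it has a match, in which the last $J+1$ letters have discrepancy $\pm K$ rather than $\pm(K+1)$. The result is
\begin{equation}\label{e.gf}
\sum_{n\ge0}t^n\,\E\bigl[e^{i\theta\cou_n+i\omega\dis'_n}\bigr]=\frac1{1-\Gamma},
\end{equation}
where
\begin{multline}\label{e.Gamma}
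\Gamma=\frac t2\Bigl(e^{i\theta}\cos\omega+(1-p)e^{-i\theta}\cos\omega+pe^{-i\theta}\\
+p\,\E\bigl[t^Je^{-i\theta K}(\cos K\omega-\cos(K+1)\omega)\bigr]\Bigr).
\end{multline}

\subsection{How a word changes the stack}\label{ss.stack}

The {\bf profile} of a stack is the function $f$ such that $f(k)$ is the number of hamburgers minus the number of cheeseburgers among the top $k$. Suppose a word acts on a stack with profile $f$ and infinitely many burgers of each type. Suppose its reduced form has $a$ orders and $b$ burgers. Let $\tilde f$ be the new profile, let $W$ be the discrepancy of the $a$ old burgers that are removed, and let $\Delta=\tilde f(b)-W$ be the change in $\dis$.

\begin{lemma}\label{l.stack}
\begin{enumerate}
\item[(a)] Let $\ell\ge0$ be the least integer with $\ell\ge|f(a+\ell)-W|$. Then $\tilde f(b+k)=\Delta+f(a+k)$ for all $k\ge\ell$. The burgers at depths $b+1,\ldots,b+\ell$ in the new stack all have the same type, and $|W-f(a)|\le2\ell$.
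\item[(b)] Suppose the first $k$ old burgers to be removed have discrepancy $W_k$, and the next is removed by an $\FO$. That burger is a hamburger if $W_k<f(k)$ and a cheeseburger if $W_k>f(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The removed burgers are the highest $(a+W)/2$ hamburgers and the highest $(a-W)/2$ cheeseburgers. They all lie among the top $a+k$ exactly when $k\ge|f(a+k)-W|$, and then the formula for $\tilde f$ holds. The difference between the two sides of this inequality is even, starts at or below zero, and has increments $0$ or $2$. So $\ell=|f(a+\ell)-W|=|\tilde f(b+\ell)-\tilde f(b)|$, which gives the rest of (a). For (b), if $W_k<f(k)$ then every cheeseburger among the top $k$ has been removed but some hamburger has not. The other case is symmetric.
\end{proof}

For the word $X(1)\cdots X(n)$, the numbers of old hamburgers and cheeseburgers removed are $-\min_{k\le n}(\cou_k\pm\dis_k)/2$. Hence
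\begin{equation}\label{e.ab}
\bigl|a+\min_{k\le n}\cou_k\bigr|\le\max_{k\le n}|\dis_k|,\qquad b=a+\cou_n .
\end{equation}

\subsection{Moments and tightness}\label{ss.tight}

\begin{proposition}\label{p.moments}
For each $r$, we have $\|\dis_n\|_r\lesssim\sqrt{V(n)}$ for all $p$ and $n\ge1$.
\end{proposition}

\begin{proof}
We may take $r\ge4$ to be an integer. Let $U$ be either $V$ on the range $n\le T^2$, or the function $U(n)=n$ on all $n$. In both cases $U(k)\lesssim(k/n)^{3/4}U(n)$ for $k\le n$. Cut a word of length $Rn$ into $R$ blocks. Up to the unmatched $\FO$'s of the blocks, $\dis_{Rn}$ is a sum of $R$ independent copies of $\dis'_n$. Rosenthal's inequality and Lemma \ref{l.second} give
$$\frac{\|\dis_{Rn}\|_r}{\sqrt{U(Rn)}}\le C_rR^{1/4-3/8}\frac{\|\dis_n\|_r}{\sqrt{U(n)}}+C_{r,R}.$$
Fix $R$ with $C_rR^{-1/8}\le1/2$. Then the ratio is bounded along powers of $R$. Writing $n$ in base $R$ gives $\|\dis_n\|_r\lesssim\sqrt{U(n)}$ in general. This proves the proposition for $n\le T^2$. With $U(n)=n$, dyadic chaining gives $\|\max_{k\le n}|\dis_k|\|_r\lesssim\sqrt n$. So the variables in \eqref{e.ab} satisfy $\|a\|_r+\|b\|_r\lesssim\sqrt n$.

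Now let $n\ge T^2$, so that $p>1/2$. Let $f$ and $\tilde f$ be the profiles at times $0$ and $n$, and put $f^*(k)=\max_{j\le k}|f(j)|$. Let $M(s)$ be the sum of the suprema of $|h_{s'}+\eps s'|$ and $|c_{s'}+\eps s'|$ over $s'\le s$. By the second observation in Section \ref{ss.walks}, the steps up to time $s$ reveal at least $2\eps s-M(s)$ burgers of the stack, and $|f|\le M(s)$ on these. Thus
$$f^*(k)\le M(k/\eps),$$
because either $M(k/\eps)\le k$ and at least $k$ burgers have been revealed, or the bound is trivial. By Rosenthal's inequality and Lemma \ref{l.nu},
\begin{equation}\label{e.fstar}
\|f^*(k)\|_r\lesssim\sigma\sqrt k+\eps T(k/T)^{1/r}\lesssim\sigma\sqrt k\qquad(k\ge T).
\end{equation}
The same bound holds for $\tilde f^*$ by stationarity.

Let $k_j=2^j\lceil\sqrt n\rceil$. Let $I$ be the first $j$ such that $a,b\le k_j$ and $2\tilde f^*(2k_j)<k_j$. Since $\sigma^2\le2T\le2\sqrt n$, Markov's inequality gives $\P(I>j)\lesssim2^{-js}$ for every fixed $s$. In Lemma \ref{l.stack}(a) we must have $\ell<k_I$, and so $\ell\le2\tilde f^*(2k_I)$. Hence
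$$|\dis_n|\le|\tilde f(b)|+|f(a)|+2\ell\le f^*(k_I)+5\tilde f^*(2k_I).$$
Summing over the values of $I$, and using Cauchy--Schwarz and \eqref{e.fstar}, we get $\|\dis_n\|_r\lesssim\sigma n^{1/4}\asymp\sqrt{V(n)}$.
\end{proof}

By \eqref{e.Vgrowth}, $\|\dis_{nt}-\dis_{ns}\|_r\lesssim|t-s|^{1/4}\sqrt{V(n)}$ for $|t-s|\le1$. Kolmogorov's criterion with $r>4$ shows that the processes
$$t\mapsto\bigl(\cou_{nt}/\sqrt n,\ \dis_{nt}/\sqrt{V(n)}\bigr)$$
are tight, uniformly in $p$ and $n$, and all their moments at fixed times are bounded. In each case of Theorem \ref{t.main}, the normalization of $\dis$ is comparable to $\sqrt{V(n)}$. It remains to identify the law of the increments over finitely many consecutive intervals. By stationarity we may assume that the first interval starts at $0$.

\subsection{Proof of Theorem \ref{t.main}: Brownian motion}\label{ss.bm}

Assume $n/T^2\to0$ and pass to a convergent subsequence. By Lemma \ref{l.second}, on any bounded interval of rescaled time we may replace the increment of $\dis$ by $\dis'$ of the corresponding word. So the limit is continuous with stationary independent increments. By the symmetry $\dis\to-\dis$, it has the form $(B,\varsigma B')$ with $\varsigma\ge0$. We must show that $\varsigma=1$.

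Fix $\kappa,\xi>0$. In \eqref{e.gf} take $\theta=0$, $t=e^{-\kappa^2/(2n)}$ and $\omega=\xi/\sqrt{V(n)}$. The left side divided by $n$ tends to $2/(\kappa^2+\varsigma^2\xi^2)$. We have $\Gamma=t(1-g_t)$, where
$$g_t=(1-\tfrac p2)(1-\cos\omega)-\tfrac p2\,\E\bigl[t^J(\cos K\omega-\cos(K+1)\omega)\bigr].$$
So it suffices to show that $ng_t\to\xi^2/2$. By \eqref{e.killing} and Lemma \ref{l.second},
$$n|g_t-g_1|\lesssim\omega(1+\E N_n)\to0.$$
Expanding $\cos(K+1)\omega$ and using $\E K\le1$ gives
$$2g_1/\omega^2=1-p-p\,\E[\sin K\omega]/\omega+O(\omega).$$

We compare this with $A(\omega)=1-p-p\,\E[1-e^{-K\omega}]/\omega$. By \eqref{e.oneoverm}, $A(\omega)=\alpha(k)+O(\omega)$, where $y(k)=1-e^{-\omega}$. Lemma \ref{l.scales} shows that $\omega=o(\alpha(n))$ and that $A(\omega)\sim A(2\omega)\sim\alpha(n)$. For $x\ge0$ we have $|\sin x-(1-e^{-x})|\lesssim(1-e^{-x})^2$, and
$$p\,\E[(1-e^{-K\omega})^2]/(2\omega)=A(2\omega)-A(\omega)=o(\alpha(n)).$$
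Hence $2g_1/\omega^2\sim\alpha(n)$, which says that $ng_1\to\xi^2/2$. Since $V(n)\sim v_n$, case 1 follows. \qed

\subsection{Proof of Theorem \ref{t.main}: the Brownian snake}\label{ss.snake}

Assume $n/T^2\to\infty$. Put $w_n=\sigma n^{1/4}$, and note that $w_n=o(\sqrt n)$. We first look at a single stack.

\begin{lemma}\label{l.profile}
Let $f$ be the profile at time $0$, linearly interpolated. The processes $(\cou_{-nt}/\sqrt n)_{t\ge0}$ and $(f(x\sqrt n)/w_n)_{x\ge0}$ converge jointly to independent standard Brownian motions.
\end{lemma}

\begin{proof}
Run the walks up to time $s(x)=x\sqrt n/(2\eps)$. By Lemma \ref{l.nu}, the squared jumps of $c-h$ have expected sum $2\nu_2s(x)=xw_n^2$. The fourth powers of the jumps have expected sum
$$2\nu_4s(x)\lesssim xw_n^4\,T/\sqrt n=o(w_n^4).$$
This quantity is also the variance of the sum of squares.

Condition on the Poisson times and on each step up to exchanging the two types within it. This determines $\cou$ at all negative times, and leaves the signs of the jumps of $c-h$ independent and uniform. By the functional central limit theorem under Lyapunov's condition, the conditional law of $(c-h)_{s(x)}/w_n$ converges in probability to Wiener measure. So this process is asymptotically a Brownian motion independent of $\cou$.

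The same moment estimates show that the martingale $M_s=h_s+\eps s$, rescaled in the same way, has a continuous limit. Now
\begin{equation}\label{e.reflect}
h_s-\min_{s'\le s}h_{s'}=\sup_{s'\le s}\bigl(M_s-M_{s'}-\eps(s-s')\bigr).
\end{equation}
Times with $s-s'\ge s(\delta)$ do not contribute, since $\delta\sqrt n\gg w_n$. The other times are controlled by the modulus of continuity of $M$. So \eqref{e.reflect} is $o(w_n)$ in probability, locally uniformly in $x$, and the same holds for $c$. Thus the steps up to time $s(x)$ reveal $x\sqrt n+O(w_n)$ burgers, with discrepancy $(c-h)_{s(x)}+o(w_n)$. The lemma follows.
\end{proof}

Fix $0=t_0<\dots<t_k$ and cut the word into blocks at the times $\lfloor nt_i\rfloor$. Let the reduced form of block $i$ have $a_i$ orders and $b_i$ burgers. These $b_i$ burgers form the top of the stack that we would get by giving the block an independent past. Apply Lemma \ref{l.profile} to these $k$ independent stacks and to the stack at time $0$. We obtain, in the limit, Brownian motions $F^0,\ldots,F^k$ that are independent of each other and of the limit $B$ of the count. Since $\dis$ is tight on the scale $w_n=o(\sqrt n)$, equation \eqref{e.ab} gives
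$$a_i/\sqrt n\to\bar a_i=B_{t_{i-1}}-\min_{[t_{i-1},t_i]}B,\qquad b_i/\sqrt n\to\bar b_i=B_{t_i}-\min_{[t_{i-1},t_i]}B .$$

The true stack at each time $\lfloor nt_i\rfloor$ also obeys Lemma \ref{l.profile}. So its longest run of one type within depth $O(\sqrt n)$ is $o(w_n)$. Hence $\ell=o(w_n)$ in Lemma \ref{l.stack}(a). By induction, the rescaled profiles converge to functions $f_i$, and the rescaled increments of $\dis$ converge to numbers $\Delta_i$, where $f_0=F^0$ and
$$\Delta_i=F^i(\bar b_i)-f_{i-1}(\bar a_i),\qquad f_i(x)=\begin{cases}F^i(x)&x\le\bar b_i,\\ \Delta_i+f_{i-1}(x-\bar b_i+\bar a_i)&x\ge\bar b_i.\end{cases}$$
In words, we erase a length $\bar a_i$ of the path and attach a fresh Brownian piece of length $\bar b_i$. Given $B$, the $\Delta_i$ are jointly centered Gaussian. The sum $\Delta_{i+1}+\dots+\Delta_j$ is the difference of two independent Brownian increments, of lengths $B_{t_j}-\min_{[t_i,t_j]}B$ and $B_{t_i}-\min_{[t_i,t_j]}B$. This is the law of the increments of $Z$, which proves case 2. \qed

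\subsection{A L\'evy exponent on the crossover scale}\label{ss.exponent}

From now on $\eps\downarrow0$. Note that $T$ grows faster than any power of $1/\eps$. Fix $\kappa\ge0$, let $t=e^{-\kappa^2/(2T^2)}$, and define, for $\re v\ge0$,
$$R^\eps_\kappa(v)=\frac T\eps\,\psi_t\bigl(e^{-v/(\eps T)}\bigr)-\frac v\eps .$$
To describe the limit, let $\rho=\rho(\kappa)\ge1/\pi$ solve $\rho\log(\pi\rho)=\pi\kappa$. Write $v=\rho\cosh\pi z$ with $|\im z|\le1/2$, and set
$$R_\kappa(v)=v\bigl(z^2+\tfrac14+\kappa^2/\rho^2\bigr)+2\kappa z\sinh\pi z .$$
This expression is even in $z$. So $R_\kappa$ is analytic in the open half-plane, continuous on its closure, and real for $v>0$. Putting $z=s+i/2$, so that $v=i\xi$ with $\xi=\rho\sinh\pi s$, one finds that $\re R_\kappa(i\xi)=-\Phi(\xi,\kappa)$, where
\begin{equation}\label{e.Phi}
\Phi(\xi,\kappa)=\frac\xi\pi\operatorname{arsinh}\frac\xi\rho+\kappa\sqrt{1+\xi^2/\rho^2}.
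\end{equation}
The same substitution shows that $R=R_\kappa$ solves
\begin{equation}\label{e.RH}
(\re R(i\xi))^2-\xi\im R(i\xi)=\kappa^2 .
\end{equation}
The choice of $\rho$ ensures that $z+\kappa/\rho=\pi^{-1}\log(2\pi v)+O(|v|^{-2})$ for large $v$. Therefore $R_\kappa(v)=v(\frac14+\pi^{-2}\log^2(2\pi v))+o(1)$ for every $\kappa$, and $R_\kappa-R_0$ is bounded.

\begin{lemma}\label{l.R}
As $\eps\downarrow0$, $R^\eps_\kappa\to R_\kappa$ uniformly on bounded subsets of $\{\re v\ge0\}$.
\end{lemma}

\begin{proof}
Put $K'=K/(\eps T)$. Using $p(1-\E K)=\eps$ we have, locally uniformly in $v$,
$$R^\eps_\kappa(v)=\frac{pT}\eps\,\E[e^{-vK'}-1+vK']-\frac{pT}\eps\,\E[(1-t^{J+1})e^{-vK'}]+o(1).$$
Lemma \ref{l.nu} gives $(pT/\eps)\E[K'^2]\le2$. By \eqref{e.killing}, Lemma \ref{l.second} and $V(T^2)\asymp\eps^2T^2$, we have $(pT/\eps)\E[1-t^{J+1}]\lesssim1$. So both terms are locally bounded and, by Cauchy--Schwarz, locally Lipschitz, uniformly in $\eps$. The second term is bounded on the whole half-plane. Let $R$ be a subsequential limit of $R^\eps_\kappa$.

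Equation \eqref{e.quad} at $\xi=0$ gives $1-u_t(0)=O(1/T)$. Also $|u_t(\lambda)-u_t(0)|\le|\lambda|\E\tau=|\lambda|/\eps$. So for fixed $v$ we can write $u_t(v/T)=e^{-v_\eps/(\eps T)}$ with $v_\eps$ bounded. Equation \eqref{e.inverse} becomes $v=v_\eps+\eps R^\eps_\kappa(v_\eps)$, and hence
\begin{equation}\label{e.uexp}
u_t(v/T)=1-\frac v{\eps T}+\frac{R(v)+o(1)}T .
\end{equation}
If $\kappa=0$, comparing with \eqref{e.dual} gives $R(v)=\lim v\,m(1/v)$. By Lemma \ref{l.explicit}, for real $v>1$ this limit is $v\,m(1/v)$ computed at $\eps=0$, which is $R_0(v)$. So $R=R_0$.

Now let $\kappa>0$. Inserting \eqref{e.uexp} with $v=i\xi$ into \eqref{e.quad}, and multiplying by $T^2$, shows that $R$ solves \eqref{e.RH}. We also know that $R-R_0$ is bounded and that $\re R\le0$ on the imaginary axis. Thus $\delta=R-R_\kappa$ is bounded and analytic, and on the axis
$$\re\delta\cdot\re(R+R_\kappa)=\xi\im\delta,\qquad \re(R+R_\kappa)\le-\Phi<0 .$$
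It follows that $\delta$ takes no nonzero real value on the axis. Since $\Phi/|\xi|\to\infty$, it also follows that $\re\delta\to0$ at infinity along the axis, and so in the whole half-plane by the Poisson formula.

Suppose $\delta\not\equiv0$. Then $\delta$ is not constant. Its set of nonzero real values is open by the open mapping theorem, closed in $\R\setminus\{0\}$ because $\re\delta\to0$ at infinity, and bounded. So this set is empty. But $\delta$ is real for $v>0$, so it vanishes there, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t.main}: the crossover}\label{ss.cross}

The idea is to split a word at its last unmatched $\FO$. On the crossover scale each part is described by a L\'evy process, and the unmatched $\FO$'s push the discrepancy toward the old profile at unit speed.

Call a word a {\bf piece} if its last letter is its only unmatched $\FO$. (These are the increments of the forward exploration in \cite{DHPW}.) Every finite word factors uniquely as
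\begin{equation}\label{e.factor}
w=P_1\cdots P_j\,Q_{j'}\cdots Q_1,
\end{equation}
where the $P_i$ are pieces and the $Q_i$ are steps, and every such product is allowed. Both $\cou$ and $\dis'$ are additive over the factors. The product weights of the pieces sum to one. Indeed, \eqref{e.ost} gives $(n+1)\P(J>n)\ge1-\E K>0$, so $\E N_n\to\infty$ and the renewal process of unmatched $\FO$'s does not terminate.

Let $\hat P$ and $\hat Q$ be the expectations of $t^{|w|}e^{i\theta\cou(w)+i\omega\dis'(w)}$ for a random piece and a random step, where $|w|$ is the number of letters. With $x_\pm=e^{-i\theta\mp i\omega}$, we have
$$1-\hat Q=-\tfrac14\bigl(\psi_t(x_+)+\psi_t(x_-)\bigr),\qquad 1-\Gamma=(1-\hat P)(1-\hat Q),$$
by \eqref{e.gf} and \eqref{e.factor}. Expressing $G_t$ through $\psi_t$ in \eqref{e.Gamma} gives
\begin{multline}\label{e.Gamma2}
4(1-\Gamma)=(e^{-i\omega}-1)\psi_t(x_+)+(e^{i\omega}-1)\psi_t(x_-)\\
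+4\cos\omega-4t\cos\theta+4(1-p)te^{-i\theta}\sin^2\omega .
\end{multline}

Take $t=e^{-\kappa^2/(2T^2)}$ with $\kappa>0$, $\omega=\xi/(\eps T)$ and $\theta=\vartheta/T$. By Lemma \ref{l.R},
$$T\psi_t(x_\pm)=\pm i\xi+\eps\bigl(i\vartheta+R_\kappa(\pm i\xi)+o(1)\bigr).$$
After multiplication by $T^2$, the first line on the right of \eqref{e.Gamma2} is $2\xi^2/\eps+2\xi\im R_\kappa(i\xi)+o(1)$. The second line is $-2\xi^2/\eps+2\kappa^2+2\vartheta^2+o(1)$. By \eqref{e.RH} their sum tends to $2(\Phi^2+\vartheta^2)$. We conclude that
\begin{equation}\label{e.PQ}
1-\hat Q\sim\frac\eps{2T}(\Phi-i\vartheta),\qquad 1-\hat P\sim\frac1{\eps T}(\Phi+i\vartheta).
\end{equation}

The function $\Phi$ is continuous up to $\kappa=0$ and vanishes at the origin. So there is a L\'evy process $(\Lambda,\Theta)$ with
$$\E\bigl[e^{i\xi\Lambda_x-\kappa^2\Theta_x/2}\bigr]=e^{-x\Phi(\xi,\kappa)}.$$
For random walks with i.i.d.\ increments, convergence in law at one time implies convergence in the Skorokhod topology \cite[Theorem 16.14]{Kal}. Thus the triple $(\cou/T,\ \dis'/(\eps T),\ \text{length}/T^2)$ converges, as a process in $x$, to $(-x,\Lambda_x,\Theta_x)$ when summed over $\lfloor\eps Tx\rfloor$ i.i.d.\ pieces. It converges to $(x,\Lambda_x,\Theta_x)$ when summed over $\lfloor2Tx/\eps\rfloor$ i.i.d.\ steps.

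\medskip\noindent{\bf The limiting move.}
Given a function $f$ and numbers $a,b>0$, take independent copies $(\Lambda,\Theta)$ and $(\Lambda',\Theta')$ of this process. Let $Y$ be the $1$-Lipschitz function with $Y(0)=0$ and
\begin{equation}\label{e.Y}
Y'=\sgn(f+\Lambda-Y)\quad\text{a.e.\ on }\{f+\Lambda\ne Y\}.
\end{equation}
There is at most one such function, since two solutions satisfy $(Y-\tilde Y)(Y'-\tilde Y')\le0$ a.e. Existence will follow from the argument below. The {\bf move} has duration $\Theta_a+\Theta'_b$, increment $\Delta=\Lambda_a-Y(a)+\Lambda'_b$, and output
$$\tilde f(x)=\begin{cases}\Lambda'_x&x<b,\\ \Delta+f(x-b+a)&x\ge b.\end{cases}$$
Start with $f$ an independent copy of $\Lambda$. Perform $k$ moves in succession, with parameters $(a_i,b_i)$, durations $\theta_i$ and increments $\Delta_i$.

Let $(B,Z^*)$ be any subsequential limit in case 3, and let $(\delta_iB,\delta_iZ^*)$ be its increments over consecutive intervals of lengths $s_1,\ldots,s_k$. We claim that for all $\kappa_i>0$ and all bounded continuous $F$,
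\begin{multline}\label{e.law}
\int_{\R_+^k}e^{-\sum\kappa_i^2s_i/2}\,\E\bigl[F\bigl((\delta_iB,\delta_iZ^*)_{i\le k}\bigr)\bigr]\,ds\\
=2^k\int_{\R_+^{2k}}\E\Bigl[e^{-\sum\kappa_i^2\theta_i/2}F\bigl((b_i-a_i,\Delta_i)_{i\le k}\bigr)\Bigr]\,da\,db .
\end{multline}
The expectation on the left is continuous in $s$. So \eqref{e.law} determines the law of $(B,Z^*)$, and case 3 follows from the claim.

The left side is the limit of $T^{-2k}$ times a sum over the lengths of $k$ consecutive blocks. By \eqref{e.factor}, we may sum instead over the numbers of pieces and steps in each block, taking all pieces and steps to be independent. Write these numbers as $\lfloor\eps Ta_i\rfloor$ and $\lfloor2Tb_i/\eps\rfloor$. The sum becomes $2^k$ times an integral over the $a_i$ and $b_i$. By \eqref{e.PQ} with $\xi=\vartheta=0$, the integrand is $O(e^{-\sum\kappa_i(a_i+b_i)/2})$. So it suffices to show that, for fixed $a_i$ and $b_i$, the discrete blocks converge in law to the moves.

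\medskip\noindent{\bf Convergence of profiles.}
Say that profiles $f_\eps$ {\bf converge regularly} to $f$ if, for a.e.\ $x>0$, we have $f_\eps(k_\eps)/(\eps T)\to f(x)$ whenever $k_\eps/T\to x$.

Index the walks $h$ and $c$ by the number $j=\lfloor2Tx/\eps\rfloor$ of steps. The joint transform of one step is $1+\frac14(\psi_t(x_1)+\psi_t(x_2))$. So Lemma \ref{l.R} shows that the centered walks $(h_j+\eps j/4)/(\eps T)$ and $(c_j+\eps j/4)/(\eps T)$ converge to L\'evy processes, jointly with the rescaled length. Their difference converges to the copy of $\Lambda$ found above. By Skorokhod's representation theorem, we may assume that all the walks, for all blocks and for the initial stack, converge almost surely.

The first $j$ steps reveal $Tx+O(\eps T)$ burgers. Their discrepancy differs from $c_j-h_j$ by two terms of the form \eqref{e.reflect}. As in Lemma \ref{l.profile}, these terms are $o(\eps T)$ along any sequence with $\eps j/(2T)\to x$, provided both limiting processes are continuous at $x$. Hence the initial profile converges regularly to a copy of $\Lambda$. Likewise, the profile of the burgers left by a block converges regularly to $\Lambda'$ on $(0,b)$. These burgers number $bT+o(T)$ and have total discrepancy $O(\eps T)$.

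\medskip\noindent{\bf Convergence of one block.}
Suppose a block acts on a stack whose profile converges regularly to $f$. Let $Y_i$ be the discrepancy of the burgers taken by the final letters of $P_1,\ldots,P_i$. The increments of $Y_i$ are $\pm1$, so $Y_{\lfloor\eps Tx\rfloor}/(\eps T)$ has subsequential uniform limits $Y$, and each is $1$-Lipschitz.

Just before the last letter of $P_i$, the number of old burgers removed is $-\cou(P_1\cdots P_i)-1$. This is $Tx+o(T)$ when $i/(\eps T)\to x$. Their discrepancy is $Y_{i-1}-\dis'(P_1\cdots P_i)$. Take $x$ at which the profile converges regularly, $\Lambda$ is continuous, and $f+\Lambda\ne Y$. By Lemma \ref{l.stack}(b), for small $\eps$ we have
$$Y_i-Y_{i-1}=\sgn(f+\Lambda-Y)(x)$$
for all $i$ with $i/(\eps T)$ in a fixed neighborhood of $x$. Thus $Y$ solves \eqref{e.Y}, and by uniqueness the whole sequence converges.

The change in $\dis$ across the block is $\dis'(w)-Y_{\lfloor\eps Ta\rfloor}$. Since $\Lambda$ and $\Lambda'$ are a.s.\ continuous at $a$ and $b$, this change divided by $\eps T$ tends to $\Delta$. Similarly the rescaled count tends to $b-a$ and the rescaled length to $\Theta_a+\Theta'_b$.

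Finally, in Lemma \ref{l.stack}(a) we have $W=O(\eps T)$, and the old profile is $O(\eps T)$ at a.e.\ rescaled depth. So $\ell=o(T)$, and the new profile converges regularly to $\tilde f$. Induction over the blocks proves \eqref{e.law} and completes the proof of Theorem \ref{t.main}. \qed

\begin{remark}
A diagonal argument with cases 1 and 2 shows that $\E[(Z^*_t)^2]\sim t\log^2t/(4\pi^2)$ as $t\downarrow0$, and that $\E[(Z^*_t)^2]\sim2\sqrt{8t/\pi}$ as $t\to\infty$. So $Z^*$ is neither a Brownian motion nor the head of a Brownian snake.
\end{remark}

\subsection{Proof of Theorem \ref{t.var}}

The upper bound is Proposition \ref{p.moments}. Arguing by contradiction along sequences, cases 1 and 2 of Theorem \ref{t.main} give an integer $C_0$ such that the lower bound holds for $C_0\le n\le T^2/C_0$ and for $n\ge C_0T^2$. For $T^2/C_0\le n\le C_0T^2$, take $k=C_0^2$. Stationarity and \eqref{e.Vgrowth} give
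$$k^2\Var[\dis_n]\ge\Var[\dis_{kn}]\gtrsim V(kn)\gtrsim V(n).$$
For $n<C_0$ we have $\Var[\dis_n]\ge4^{-n}$ and $V(n)\le4n$. \qed

\section{Random planar maps}\label{s.maps}

The bijection of \cite[Section 4]{She} turns the word $X$ into an infinite critical FK planar map with $\sqrt q=2p/(1-p)$. The map carries a spanning tree and a dual spanning tree. At time $n$, the exploration path runs between points of these trees at relative heights $(\cou_n+\dis_n)/2$ and $(\cou_n-\dis_n)/2$.

When $q>4$, the two height functions agree to first order and encode the same continuum tree. Theorem \ref{t.main} gives the next order. Their difference, divided by $\sigma n^{1/4}$, converges to Brownian motion indexed by that tree. In this notation $\sqrt q=2\cosh2\beta$, so that
$$\sigma^2=2\tanh^2\beta\prod_{j\ge1}\coth^4(j\beta)-1,\qquad T\sim\frac1{4\pi^2}\exp\Bigl(\frac{2\pi^2}{\sqrt{q-4}}\Bigr)\quad\text{as }q\downarrow4 .$$
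For $q$ slightly above $4$, a stretch of the exploration with many triangles, but far fewer than $T^2$, is still encoded by a planar Brownian motion. This is the same limit as at $q=4$ \cite{DHPW}, and it is the process that appears in the mating of trees for critical Liouville quantum gravity \cite{AHPS}.

\appendix
\section{Background: other topologies and open questions}

Our theorems concern the encoding walk of the infinite map. Much is known in other settings when $q$ is fixed. For $0<q<4$, Gwynne and Sun \cite{GS} found the scaling limit of the walk conditioned to encode a finite map. For $q>4$, Feng \cite{Feng} proved that the infinite map converges to the infinite continuum random tree as a metric measure space. Recent preprints of OpenAI treat finite maps, with Liouville quantum spheres as limits for $q\le4$ \cite{OA2} and the continuum random tree for $q>4$ \cite{OA1}. None of these results is used above.

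We leave two questions open. The first is the finite-volume version of Theorem \ref{t.main}, in which the word is conditioned to reduce to the empty word. For fixed $p>1/2$ one expects the snake driven by a Brownian excursion, with the same constant $\sigma$. The second concerns $(B,Z^*)$, which we have described only through its finite-dimensional laws. It would be interesting to know whether it encodes a random surface that resembles critical Liouville quantum gravity at small scales and a tree at large scales.

\end{document}
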